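# The Han–Kobayashi region is not the capacity region of the Gaussian interference channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Han–Kobayashi inner bound is not tight for the two-user scalar Gaussian interference channel, even with arbitrary input distributions, auxiliary variables and power control. For every pair of nonzero weak cross gains and every $n$, there are powers at which even the $n$-letter Han–Kobayashi region is strictly smaller than the capacity region. For equal cross gains close to one, there are powers at which the sum capacity strictly exceeds the single-letter Han–Kobayashi sum rate.

## 1. Introduction

Consider the real channel
$$Y_1=X_1+\alpha X_2+Z_1,\qquad Y_2=\beta X_1+X_2+Z_2,$$
with standard Gaussian noises, average power constraints $P_1,P_2$, and capacity region $\mathcal C$. Put $a=\alpha^2$ and $b=\beta^2$. We assume weak interference: $0<a,b<1$.

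An *$n$-letter scheme* is a law $p(q)p(u_1,x_1|q)p(u_2,x_2|q)$ with $X_i\in\mathbb R^n$ and $E|X_i|^2\le nP_i$. The variables $Q,U_1,U_2$ take values in arbitrary standard Borel spaces. The $n$-letter Han–Kobayashi (HK) region $\mathcal H_n$ is the closure of the set of nonnegative pairs that, for some such scheme, satisfy
$$
\begin{aligned}
nR_1&\le I(X_1;Y_1|U_2Q), &&\text{(H1)}\\
nR_2&\le I(X_2;Y_2|U_1Q), &&\text{(H2)}\\
n(R_1+R_2)&\le A:=I(X_1U_2;Y_1|Q)+I(X_2;Y_2|U_1U_2Q), &&\text{(H3)}\\
n(R_1+R_2)&\le B:=I(X_2U_1;Y_2|Q)+I(X_1;Y_1|U_1U_2Q), &&\text{(H4)}\\
n(R_1+R_2)&\le I(X_1U_2;Y_1|U_1Q)+I(X_2U_1;Y_2|U_2Q), &&\text{(H5)}\\
n(2R_1+R_2)&\le I(X_1U_2;Y_1|Q)+I(X_1;Y_1|U_1U_2Q)+I(X_2U_1;Y_2|U_2Q), &&\text{(H6)}\\
n(R_1+2R_2)&\le I(X_2U_1;Y_2|Q)+I(X_2;Y_2|U_1U_2Q)+I(X_1U_2;Y_1|U_1Q). &&\text{(H7)}
\end{aligned}
$$
The HK theorem [1], in the form given in [2] and [3, Ch. 6], states that $\mathcal H_n\subseteq\mathcal C$ for every $n$. Whether $\mathcal H_1=\mathcal C$ for the Gaussian channel, and whether Gaussian inputs suffice, are long-standing questions.

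### Previous results

HK is tight under strong interference [1, 4] and is always within one bit of capacity [5]. It attains the sum capacity under noisy interference [6–8], a result extended to vector channels by Shang and Poor [9], among others. It also attains the corner points of the capacity region [10].

Nair, Xia and Yazdanpanah [11] showed that HK is not tight for certain *discrete* channels. For the Gaussian channel, Nair and Ng [12] showed that multi-letter HK with Gaussian inputs gives nothing beyond single-letter HK with Gaussian inputs and power control.

Abbe and Zheng [13] and Liu [14] showed that non-Gaussian inputs can beat Gaussian inputs when power control is not allowed. Liu also showed that, on the Z-channel, his counterexamples do not survive power control.

Some preprints [15, 16] argue that rate splitting with Gaussian codebooks achieves capacity. For the standard operational definition of capacity, that conclusion is incompatible with Theorem 1 below.

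### New results

Both theorems use the powers
$$P_1=\rho^{k+1},\qquad P_2=\rho^{k}.\tag{1}$$

**Theorem 1.** *Let $0<|\alpha|,|\beta|<1$ and $n\ge1$. For every sufficiently large even integer $k$ there is $\rho_0$ such that $\mathcal H_n\subsetneq\mathcal C$ for all $\rho\ge\rho_0$.*

**Theorem 2.** *There is $a_0<1$ with the following property. If $a=b\in(a_0,1)$, then for every sufficiently large even integer $k$ there are $c,\rho_0>0$ such that, for all $\rho\ge\rho_0$,*
$$\max_{\mathcal C}(R_1+R_2)\ \ge\ \max_{\mathcal H_1}(R_1+R_2)+\frac{c}{P_1}.$$

In particular, HK with Gaussian inputs and power control does not achieve capacity. By [12], neither does the union of its multi-letter Gaussian extensions.

### Idea of the proof

Consider rate pairs whose sum is within $O(1/P_2)$ of the HK maximum. Both outputs must then be extremely close to Gaussian. This forces about $k$ moments of $X_2$ to be nearly Gaussian for most values of $Q$. So user 2 essentially cannot use power control, although its higher moments remain free.

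In this window, $R_2$ is limited by $I(W;W+N)$, where $W$ is the normalized $X_2$ and $N$ is the normalized private part of $X_1$. The loss in sum rate is proportional to the Fisher information $J(N)$. Liu [14] isolated the same pair of functionals in a limit of the Z-channel.

For Gaussian $W$ one has $I\le J/2$. In fixed dimension, matching about $k$ Gaussian moments preserves this bound up to a factor $1+o(1/k)$. In sufficiently high dimension, it can fail by a factor $1+1/(2k)$. This difference separates $\mathcal H_n$ from $\mathcal C$.

## 2. Standard facts

Logarithms are natural, and all random vectors have finite second moments. The letters $Z,Z'$ denote standard Gaussian vectors independent of everything else. For $V\in\mathbb R^n$ with density $p$, put $J(V)=\int|\nabla p|^2/p$. The letters $c,C$ denote positive constants that may change from line to line.

**(P1)** Adding an independent vector does not increase $J$. De Bruijn's identity states that $\frac{d}{dt}h(V+\sqrt tZ)=\frac12J(V+\sqrt tZ)$. In dimension one, $h(V)\ge\frac12\log(2\pi e/J(V))$. See [17].

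**(P2)** Put $\iota_V(s)=I(V;\sqrt sV+Z)$. Then $\iota_V'=e_V/2$, where $e_V(s)$ is the minimum mean-square error [18]. The function $e_V$ is nonincreasing and $e_V(s)\le n/s$. If $S=\sqrt tV+Z'$, then
$$I(V;\sqrt sV+Z|S)=\iota_V(s+t)-\iota_V(t).$$

**(P3)** For independent $V,V'$, put
$$\psi(V,V')=I(V;V+Z)-I(V;V+V'+Z)=I(V;V'|V+V'+Z).$$
This is nonnegative and symmetric. Mutual information is convex in the channel, so $\psi$ is concave in the law of $V'$. By symmetry it is also concave in the law of $V$.

**(P4)** The squared Hellinger distance $d_H^2(f,g)=\int(\sqrt f-\sqrt g)^2$ is jointly convex and at most $D(f\|g)$. By Cauchy–Schwarz,
$$\Big|\int u\,(f-g)\Big|^2\le2\,d_H^2(f,g)\int u^2(f+g).\tag{2}$$
Since $\|\nabla\sqrt p\|_2^2=J(V)/4$, convexity gives, for $(W,W')$ independent of $V$,
$$d_H^2(V+W,V+W')\le\tfrac14J(V)\,E|W-W'|^2.\tag{3}$$

**(P5)** Let $X,V$ be conditionally independent given $T$. A set of values of $T$ of probability at most $\pi$ contributes at most
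$$\frac{n\pi}{2}\log\Big(1+\frac{E|X|^2}{n\pi}\Big)$$
to $I(X;V+\alpha X+Z|T)$. This follows from the Gaussian capacity formula and Jensen's inequality.

## 3. Mutual information versus Fisher information

Throughout, put $K_m=1+m^{-3/2}$.

### 3.1 Fixed dimension

**Lemma 1.** *Fix $n$. Let $V\in\mathbb R^n$ be the sum of a random vector and an independent nondegenerate Gaussian vector. Let $W$ be independent of $V$.*

*(i) $I(W;V+W)\le C_n\,J(V)\,(E|W|^3)^{2/3}$.*

*(ii) For every even $m\ge m_0(n)$ there is $\eta=\eta(n,m)>0$ with the following property. If all mixed moments of $W$ of order at most $m$ are within $\eta$ of those of $Z$, then*
$$I(W;V+W)\le K_m\,J(V)/2.$$

*Proof.* In this proof $C$ depends only on $n$ and on the order of differentiation. Let $p$ be the density of $V$, and put $p_x=p(\cdot-x)$ and $J=J(V)$.

Let $\phi$ be the standard Gaussian density, and let $\phi_1$ be the density proportional to $\exp(-\sqrt{1+|z|^2})$. For $m\ge4$ put
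$$\Lambda=\log m,\qquad \zeta=(1-m^{-2})\phi+m^{-2}\phi_1,\qquad f=p*\zeta,\qquad g(x)=D(p_x\|f).$$
Then
$$Eg(W)=I(W;V+W)+D(P_{V+W}\|f)\ge I(W;V+W).\tag{4}$$

*Step 1: the Gaussian average of $g$.* Since $p*\phi\le2f$, (3) gives
$$D(p*\phi\|f)\le\chi^2(p*\phi\|f)\le6\,d_H^2(p*\phi,f)\le Cm^{-2}J.$$
By (P1), $I(Z;V+Z)\le J/2$. Hence
$$Eg(Z)\le J/2+Cm^{-2}J.\tag{5}$$

*Step 2: derivatives of $g$.* For every multi-index $\gamma$ we have $|\partial^\gamma\zeta|\le C\Lambda^{|\gamma|}\zeta$. Indeed, $|\partial^\gamma\phi_1|\le C\phi_1$ and $|\partial^\gamma\phi|\le C(1+|z|)^{|\gamma|}\phi$. For $|z|>\Lambda$, the last expression is at most $Ce^{-2|z|}\phi_1\le Cm^{-2}\phi_1$.

For $|\gamma|\ge1$ it follows that
$$|\partial^\gamma f|\le C\Lambda^{|\gamma|}f,\qquad |\partial^\gamma f|\le C\Lambda^{|\gamma|-1}\,|\nabla p|*\zeta.$$
By Cauchy–Schwarz, $\int(|\nabla p|*\zeta)^2/f\le J$.

The function $\partial^\gamma\log f$ is a linear combination of products of factors $\partial^{\gamma'}f/f$ of total order $|\gamma|$. Bounding one factor in $L^2(f)$ and the others uniformly gives
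$$\|\partial^\gamma\log f\|_\infty\le C\Lambda^{|\gamma|},\qquad\int f\,(\partial^\gamma\log f)^2\le C\Lambda^{2|\gamma|}J.$$
We also have $p_x\le2f+2(\sqrt{p_x}-\sqrt f)^2$, and $d_H^2(p_x,f)\le CJ(1+|x|^2)$ by (3). Therefore
$$\int p_x\,(\partial^\gamma\log f)^2\le C\Lambda^{2|\gamma|}J(1+|x|^2).\tag{6}$$

Differentiate $g(x)=-h(V)-\int p(v)\log f(v+x)\,dv$. Since $\int\partial_if=0$, we have $\partial_ig=-\int(p_x-f)\,\partial_i\log f$. So (2) and (6) give $|\partial_ig|\le C\Lambda J(1+|x|^2)$.

For $|\gamma|\ge1$, integration by parts, Cauchy–Schwarz and (6) give
$$|\partial_i\partial^\gamma g(x)|=\Big|\int\partial_ip(v)\,\partial^\gamma\log f(v+x)\,dv\Big|\le C\Lambda^{|\gamma|}J(1+|x|).$$
Finally, $0\le g(x)\le Eg(Z)+E|g(x)-g(Z)|$. Thus, for every $\gamma$ including $\gamma=0$,
$$|\partial^\gamma g(x)|\le C\Lambda^{|\gamma|+1}J\,(1+|x|^3).\tag{7}$$

Taking $m=4$ gives $I(W;V+W)\le CJ(1+E|W|^3)$. Rescaling $V$ and $W$ by a common factor proves (i).

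*Step 3: comparison of $W$ with $Z$.* Put $\omega(x)=(1+|x|^2)^{n+2}$ and $g_0=g/\omega$. By (7), the derivatives of $g_0$ of order at most $n+4$ have $L^1$ norm at most $C\Lambda^{n+5}J$. Hence
$$|\widehat g_0(t)|\le C\Lambda^{n+5}J\,(1+|t|)^{-n-4}.$$
By Fourier inversion,
$$Eg(W)-Eg(Z)=(2\pi)^{-n}\int\widehat g_0(t)\Gamma(t)\,dt,\qquad \Gamma(t)=E\,\omega(W)e^{it\cdot W}-E\,\omega(Z)e^{it\cdot Z}.$$

Write $m=2n+4+2l$ with $l\ge1$, and assume $\eta\le1$. Then $|\Gamma|\le C$ everywhere. For $|t|\le m^{2/5}$, expand the exponential to order $2l-1$. The Taylor terms and the remainder bound involve only moments of order at most $m$, so
$$|\Gamma(t)|\le C_{n,m}\,\eta+\frac{2E[\omega(Z)(t\cdot Z)^{2l}]}{(2l)!}\le C_{n,m}\,\eta+C\Big(\frac{e^2|t|^2}{l}\Big)^{l}.$$
This is at most $m^{-2}$ when $m$ is large and $\eta$ is then chosen small.

Splitting the integral at $|t|=m^{2/5}$ gives
$$|Eg(W)-Eg(Z)|\le C(\log m)^{n+5}m^{-8/5}J.$$
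Since $8/5>3/2$, (4) and (5) prove (ii). ∎

### 3.2 High dimension

**Lemma 2.** *For every $k\ge2$ there are a dimension $d$ and independent $W,N\in\mathbb R^d$ with the following properties. The vector $W$ has finite support, and its mixed moments of order at most $k$ equal those of $Z$. Moreover, $0<J(N)<\infty$ and*
$$I(W;W+\theta N)\ge\Big(1+\frac1{2k}\Big)\frac{J(N)}2\qquad\text{for all }|\theta|\le1.$$

*Proof.* We take $W$ uniform on a code of size $d^{k+1}$. The noise $N$ is a Gaussian vector whose tails are suppressed in the direction of every codeword.

*Step 1: an alphabet.* The $k$-point Gauss–Hermite rule has distinct nodes $x_i$ and positive weights $\pi_i$, and it matches the first $k$ Gaussian moments. The Jacobian $(l\pi_ix_i^{l-1})_{l,i\le k}$ of these moments with respect to the nodes is nonsingular.

By the implicit function theorem, we can replace the weights by nearby multiples of $1/p$, for a large prime $p$, and adjust the nodes to preserve the moments. So there is a map $\chi:\mathbb F_p\to\mathbb R$ that sends the uniform law to a law with the first $k$ Gaussian moments. Fix $p$ and $\chi$.

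*Step 2: the code.* We use the standard linear construction of $k$-wise independent variables. Let $d\to\infty$ through powers of $p$. Let $\mathbb V$ be a coordinate space over $\mathbb F_p$ with $M=d^{k+1}$ elements. Draw $y_1,\dots,y_d$ independently and uniformly from $\mathbb V$, and put
$$w_f=(\chi(f\cdot y_1),\dots,\chi(f\cdot y_d)),\qquad f\in\mathbb V.$$
With probability tending to one, the following all hold:

- Any $k$ of the $y_i$ are linearly independent.
- $\big||w_f|^2-d\big|\le d^{2/3}$ for all $f\ne0$.
- $|w_f\cdot w_{f'}|\le d^{2/3}$ for all linearly independent $f,f'$.

The first property fails with probability at most $d^kp^k/M$. The other two follow from Hoeffding's inequality and a union bound over at most $M^2$ pairs.

Fix such $y_i$. Let $F$ be uniform on $\mathbb V$, and put $W=w_F$. The coordinates of $W$ are $k$-wise independent, so $W$ has the required moments.

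*Step 3: the noise.* For $f\ne0$ put $\nu_f=w_f/|w_f|$. Define
$$T=\sqrt{(2k+\tfrac12)\log d},\qquad T'=\sqrt{(2k+\tfrac23)\log d},\qquad u(x)=(\log d)^2\,(|x|-T)_+^2.$$
Let $V$ have density proportional to $e^{-\Phi}$, where
$$\Phi(v)=\tfrac12|v|^2+\sum_{f\ne0}u(\nu_f\cdot v).$$

The density of $\nu_f\cdot V$ is $e^{-x^2/2-u(x)}$ times an even function. That function is log-concave, by Prékopa's theorem that marginals of log-concave functions are log-concave [19]. It is therefore nonincreasing in $|x|$. Reweighting a law by a nonincreasing function of $|x|$ can only decrease its tail probabilities. Hence, for large $d$,
$$\Pr(|\nu_f\cdot V|>x)\le2e^{-x^2/2},\qquad\Pr(|\nu_f\cdot V|>T+1)\le3e^{-(\log d)^2}.\tag{8}$$

The gradient of $\Phi$ is Lipschitz, so integration by parts gives
$$J(V)=E\Delta\Phi(V)=d+2(\log d)^2\sum_{f\ne0}\Pr(|\nu_f\cdot V|>T)\le d+4d^{3/4}(\log d)^2.$$
Put $N=\sqrt d\,V/T'$. Then
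$$J(N)/2\le(k+\tfrac13+o(1))\log d.\tag{9}$$

*Step 4: decoding.* Rescale $W+\theta N$ to $Y=T'w_F/\sqrt d+\theta V$. Note that $T'-T\to\infty$. By (8), with probability tending to one,
$$F\ne0,\qquad\max_{f\ne0}|\nu_f\cdot V|\le T+1,\qquad|\nu_F\cdot V|\le(T'-T)/2.$$
On this event, for large $d$, we have $\nu_F\cdot Y>T+2$. For every $f$ outside the span of $F$, we have $\nu_f\cdot Y\le2T'd^{-1/3}+T+1<T+2$.

So $Y$ determines a list of at most $p$ elements that contains $F$ with probability tending to one, uniformly in $\theta$. Fano's inequality gives
$$I(W;Y)=I(F;Y)\ge(k+1-o(1))\log d.$$
Since $(k+1)/(k+\frac13)>1+\frac1{2k}$, comparison with (9) finishes the proof. ∎

## 4. Structure of the HK bounds

### 4.1 Identities

For independent $V_1,V_2\in\mathbb R^n$, write $\iota_i=\iota_{V_i}$ and define
$$
\begin{aligned}
\delta_1&=h(V_1+Z/\sqrt b)-h(V_1+Z)=\tfrac n2\log\tfrac1b-[\iota_1(1)-\iota_1(b)],\\
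\delta_2&=h(V_2+Z/\sqrt a)-h(V_2+Z)=\tfrac n2\log\tfrac1a-[\iota_2(1)-\iota_2(a)],\\
\Psi_1&=\psi(V_1,\alpha V_2),\qquad\Psi_2=\psi(\beta V_1,V_2),\\
G&=\iota_2(1)-\iota_2(a)-\Psi_2,\qquad L=\delta_1+\Psi_1.
\end{aligned}
$$
All of these are invariant under translations of $V_1$ and $V_2$. We have $0<\delta_1\le\frac n2\log\frac1b$ and $G\le\frac n2\log\frac1a$. By (P1),
$$\frac{1-b}{2b}\,J(V_1+Z/\sqrt b)\le\delta_1\le\frac{1-b}{2b}\,J(V_1).\tag{10}$$
In particular, $J(\beta V_1+Z)\le2\delta_1/(1-b)$.

Given a scheme, let $V_i$ have the conditional law of $X_i$ given $(Q,U_i)$. The quantities above become functions of $(Q,U_1,U_2)$. Directly from the definitions,
$$
\begin{aligned}
I(X_1U_2;Y_1|Q)&=h(Y_1|Q)-h(Z)-E\iota_2(a),\\
I(X_2U_1;Y_2|Q)&=h(Y_2|Q)-h(Z)-E\iota_1(b),\\
I(X_i;Y_i|U_1U_2Q)&=E[\iota_i(1)-\Psi_i],\\
I(X_2;Y_1|U_1U_2Q)&=E[\iota_2(a)-\Psi_1].
\end{aligned}
$$

We may assume $E[X_i|Q]=0$, since centering preserves all mutual informations and does not increase power. Put
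$$S_1=1+P_1+aP_2,\quad S_2=1+bP_1+P_2,\quad s_1=\tfrac12\log S_1,\quad s_2=\tfrac12\log(S_2/b),$$
$$D_i(q)=D\big(P_{Y_i|Q=q}\,\big\|\,\mathcal N(0,S_iI)\big),\qquad D_i=ED_i(Q).$$
The identities above give
$$A\le ns_1-D_1+EG,\qquad B\le ns_2-D_2-EL,\tag{11}$$
with equality when both users use full power. They also give
$$I(X_2;Y_2|U_1U_2Q)-I(X_2;Y_1|U_1U_2Q)=E[G+\Psi_1].\tag{12}$$
By the chain rule and (12), inequalities (H5) and (H7) can be written as
$$n(R_1+R_2)\le B+\Theta,\qquad\Theta:=I(U_2;Y_1|U_1Q)-I(U_2;Y_2|Q),\tag{13}$$
$$n(R_1+2R_2)\le B+E[G+\Psi_1]+I(X_2;Y_1|U_1Q).\tag{14}$$

### 4.2 An upper bound on $G$ for small $\delta_1$

**Lemma 3.** *For $0<s\le\frac12$ there are $c,C>0$, depending only on $n$ and $s$, such that all independent $V,V'\in\mathbb R^n$ satisfy*
$$\psi(V,V')\ge\iota_V(1)-\iota_V(2s)+c\,e_V(s)^2-C\,J(V'+Z)^{6/5}.$$

*Proof.* Put $S=\sqrt sV+Z'$, $W=V-E[V|S]$, $\mu=E|W|^2=e_V(s)$ and $J=J(V'+Z)$. Since $\sqrt sW=E[Z'|S]-Z'$, we have $E|W|^4\le C$. By (P2) and (P3),
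$$\psi(V,V')\ge\iota_V(1+s)-\iota_V(s)-I(W;W+V'+Z|S).$$
Lemma 1(i), Jensen's inequality and Cauchy–Schwarz give
$$I(W;W+V'+Z|S)\le CJ(E|W|^3)^{2/3}\le CJ\mu^{1/3}.$$

Next put $Y=\sqrt sW+Z$, so that
$$\iota_V(2s)-\iota_V(s)=D(P_{SWY}\|P_SP_{W|S}P_{Y|S}).$$
The function $w\cdot y$ has mean $\sqrt s\,\mu$ under the first law and mean zero under the second. Its second moment is at most $C$ under both. By (2), $\iota_V(2s)-\iota_V(s)\ge2c\mu^2$ for some $c>0$. Therefore
$$\psi(V,V')\ge\iota_V(1)-\iota_V(2s)+2c\mu^2-CJ\mu^{1/3}.$$
Young's inequality gives $CJ\mu^{1/3}\le c\mu^2+C'J^{6/5}$, which proves the claim. ∎

Apply Lemma 3 with $V=V_2$, $V'=\beta V_1$ and $s=a/2$. Using (10) and $\iota_2(1)-\iota_2(a)\le e_{V_2}(a/2)/2$, we obtain
$$G\le C\delta_1^{6/5}-c\,[\iota_2(1)-\iota_2(a)]^2,\tag{15}$$
with constants depending only on $n,a,b$.

Define
$$\kappa=\sup G/L,$$
where the supremum is over independent $V_1,V_2\in\mathbb R^n$. By (15), $\kappa<\infty$. Taking $V_1=0$ and $V_2=Z$ shows that $\kappa>0$. The constant $\kappa$ does not depend on the powers, and we will not need its value. From (15) and $G\le\frac n2\log\frac1a$,
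$$G\ge\kappa L/2\quad\Longrightarrow\quad c\le L\le C.\tag{16}$$

### 4.3 Two tools for achievability

**Lemma 4.** *(i) Suppose an $n$-letter scheme and a number $r$ satisfy*
$$\max_iI(U_2;Y_i|Q)\le nr\le\min_iI(U_2;Y_i|U_1Q).$$
*Then some pair in $\mathcal C$ has $R_2\ge r$ and $n(R_1+R_2)=\min(A,B)$.*

*(ii) Let $V_1^\circ,V_2^\circ\in\mathbb R^n$ be independent, with associated values $\delta_1^\circ,G^\circ,L^\circ$. Take $X_i\sim\mathcal N(0,P_iI)$, independent of each other and of these vectors, and put $U_i=V_i^\circ-X_i$. This scheme has $D_1=D_2=0$ and*
$$E\delta_1\le\delta_1^\circ+\frac n{2bP_1},\qquad EL\le L^\circ+\frac n{2bP_1},\qquad EG\ge G^\circ-\frac n{2aP_2}.$$

*Proof.* (i) Define $r'$ by $n(r+r')=\min_iI(U_1U_2;Y_i|Q)$. The hypothesis gives $0\le nr'\le I(U_1;Y_i|U_2Q)$ for both $i$. By the chain rule, the rates
$$nR_1=nr'+I(X_1;Y_1|U_1U_2Q),\qquad nR_2=nr+I(X_2;Y_2|U_1U_2Q)$$
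satisfy (H1)–(H7), and $n(R_1+R_2)=\min(A,B)$.

(ii) The variable $U_i$ is a Gaussian observation of $V_i^\circ$ at signal-to-noise ratio $t=1/P_i$. Given $U_i$, the vector $X_i$ is a translate of $V_i^\circ$. By (P3), this conditioning does not increase the mean of $\Psi_1$ or $\Psi_2$. By (P2), for $0<s<1$ it replaces $\iota(1)-\iota(s)$, on average, by
$$\iota(1+t)-\iota(s+t)\ge\iota(1)-\iota(s)-\frac{nt}{2s}.$$
Take $s=b$ for user 1 and $s=a$ for user 2. ∎

## 5. The high-power regime

From now on the powers are given by (1). Put
$$m=k-4,\qquad\varepsilon=\rho^{1-k}=\rho^{-m-3},\qquad\lambda=\frac{ab}{1-b}.$$
Assume that $m$ is even and $m\ge\max(6,m_0(n))$.

We hold $n,\alpha,\beta,k$ fixed and let $\rho\to\infty$. All $O(\cdot)$ and $o(\cdot)$ terms are uniform over the distributions under consideration. Note that
$$s_2-s_1=\frac{1/b-a}{2\rho}+o(1/\rho),\qquad 1/b-a>0.\tag{17}$$

### 5.1 Nearly Gaussian outputs force Gaussian input moments

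**Lemma 5.** *Let $X_1,X_2\in\mathbb R^n$ be independent and centered, with $D(P_{Y_i}\|\mathcal N(0,S_iI))\le\varepsilon$ for $i=1,2$. Then*
$$E|X_i|^2=nP_i+O(\sqrt\varepsilon P_1).\tag{18}$$
*Moreover, every $V_1$ independent of $X_2$ satisfies*
$$I(X_2;V_1+\alpha X_2+Z)\le(K_m+o(1))\,\lambda P_2\,\delta_1+O(\rho^{-2}\log\rho).\tag{19}$$

*Proof.* Put $v_i=E|Y_i|^2/(nS_i)$. The maximum-entropy bound gives $\frac n2(v_i-1-\log v_i)\le\varepsilon$, so $v_i=1+O(\sqrt\varepsilon)$. Since $ab\ne1$, we can solve for the two input powers. This gives (18).

*Step 1: characteristic functions.* Put $f_j(t)=e^{P_j|t|^2/2}\,Ee^{it\cdot X_j}$ for $j=1,2$. For $|t|\le P_1^{-1/2}$, Pinsker's inequality gives
$$f_1(t)f_2(\alpha t)=1+O(\sqrt\varepsilon),\qquad f_1(\beta t)f_2(t)=1+O(\sqrt\varepsilon).$$
Evaluating the first relation at $\beta t$ and dividing, we get
$$f_2(t)=(1+O(\sqrt\varepsilon))\,f_2(\alpha\beta t).$$
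Iterate this $l=O(\log\rho)$ times, until $|\alpha\beta|^{l}\le\varepsilon$. By (18), $f_2((\alpha\beta)^lt)=1+O(\varepsilon)$. Hence $W=X_2/\sqrt{P_2}$ satisfies
$$\big|Ee^{it\cdot W}-e^{-|t|^2/2}\big|=O(\sqrt\varepsilon\log\rho)\qquad\text{for }|t|\le\rho^{-1/2}.\tag{20}$$

*Step 2: tails.* Put $u=\rho^{-1/2}/(m+2)$. For $0\le t\le u$, expanding in exponentials and using (20) gives $E\sin^8(tW_i)=O(u^8)$. Also,
$$\frac1u\int_0^u\sin^8(tx)\,dt\ge c\min(1,u|x|)^8.$$
By Markov's inequality, the event $\mathcal E=\{\max_i|W_i|\le\rho^{1/4}\}$ satisfies $\Pr(\mathcal E^c)=O(\rho^{-2})$.

*Step 3: moments.* Put $\widetilde W_i=\sin(uW_i)/u$. For $|\gamma|\le m+2$, the monomial $\widetilde W^\gamma$ is a combination of exponentials with frequencies in the range of (20). The absolute values of its coefficients sum to at most $u^{-m-2}$. Since $u^{-m-2}\sqrt\varepsilon\log\rho\to0$ and $u\to0$,
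$$E\widetilde W^\gamma=EZ^\gamma+o(1).$$
In particular, $E|\widetilde W|^{m+2}=O(1)$.

Let $|\gamma|\le m$. By Hölder's inequality, $\mathcal E^c$ contributes $o(1)$ to $E\widetilde W^\gamma$. On $\mathcal E$ we have $W^\gamma=(1+O(\rho^{-1/2}))\widetilde W^\gamma$. Therefore $E[W^\gamma|\mathcal E]=EZ^\gamma+o(1)$.

*Step 4: the information bound.* Let $X'$ have the law of $X_2$ given $\mathcal E$. For large $\rho$, Lemma 1(ii) applies to $X'/\sqrt{P_2}$. Since adding noise increases entropy, that lemma and (10) give
$$
\begin{aligned}
I(X';V_1+\alpha X'+Z)&\le\delta_1+I(X';V_1+\alpha X'+Z/\sqrt b)\\
&\le\delta_1+\tfrac12K_m\,aP_2\,J(V_1+Z/\sqrt b)\\
&\le(1+K_m\lambda P_2)\,\delta_1.
\end{aligned}
$$
Conditioning on the indicator of $\mathcal E$ costs at most its entropy, which is $O(\rho^{-2}\log\rho)$. By (P5), the event $\mathcal E^c$ also contributes $O(\rho^{-2}\log\rho)$. This proves (19). ∎

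### 5.2 A multi-letter signalling mode

Fix $d,W,N$ from Lemma 2. They do not depend on $\rho$. Put
$$j=\frac{J(N)}{2d},\qquad r=\Big(1+\frac1{3k}\Big)j.$$
Let *mode $\star$* be the $d$-letter scheme
$$X_1\sim\mathcal N(0,P_1I),\qquad U_1=\alpha\sqrt{P_2}\,N-X_1,\qquad X_2=U_2=\sqrt{P_2}\,W,$$
where $X_1,N,W$ are independent.

**Lemma 6.** *Mode $\star$ satisfies*
$$D_i=O(1/P_1),\qquad G=0,\qquad\frac{EL}d\le\frac{j+o(1)}{\lambda P_2},\qquad\frac{I(U_2;Y_i|U_1)}d\ge\Big(1+\frac1{2k}\Big)j-o(1).$$

*Proof.* The first claim uses the familiar effect of moment matching on a Gaussian channel output [20]. The vector $Y_i/\sqrt{S_i}$ has the law of $\pm\sqrt tW+\sqrt{1-t}Z$ with $t=O(1/\rho)$. By Mehler's formula, its $\chi^2$ divergence from $Z$ is
$$\sum_{|\gamma|>k}t^{|\gamma|}\,(EH_\gamma(W))^2,$$
where the $H_\gamma$ are the orthonormal Hermite polynomials. The series converges at $t=1/2$ because $W$ has finite support. Hence $D_i=O(\rho^{-k-1})$.

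Since $U_2=X_2$, we have $G=0$ and $L=\delta_1$. By Lemma 4(ii) and (10),
$$E\delta_1\le\frac{1-b}{2b}\cdot\frac{J(N)}{aP_2}+O(1/P_1),$$
which is the third claim.

Finally,
$$Y_1+U_1=\alpha\sqrt{P_2}\,(W+N)+Z_1,\qquad Y_2+\beta U_1=\sqrt{P_2}\,(W+\alpha\beta N)+Z_2.$$
The last claim follows from data processing, lower semicontinuity of mutual information, and Lemma 2 with $\theta=1$ and $\theta=\alpha\beta$. ∎

We will combine modes by using independent copies of each to reach a common block length and letting $Q$ select the mode. In every mode that we use, $X_1\sim\mathcal N(0,P_1I)$ and $X_2$ has power $P_2$. So, per letter,
$$I(U_2;Y_i|Q)\le I(X_2;Y_i|Q)=O(1/\rho).\tag{21}$$

## 6. Proof of Theorem 1

For a rate pair, put
$$R=R_1+R_2,\qquad\Delta=\frac{s_1+\kappa s_2}{1+\kappa}-R,\qquad x=\frac{1+\kappa}\kappa\,\lambda P_2\,\Delta.$$
Thus $x$ is the normalized loss in sum rate.

### Upper bound for $\mathcal H_n$

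We show that every pair in $\mathcal H_n$ with $x<2j$ satisfies
$$R_2\le K_m\,x+o(1).\tag{22}$$
By uniformity, it suffices to treat pairs that satisfy (H1)–(H7) for some scheme.

From (11),
$$D_1+\kappa D_2+E[\kappa L-G]\le n(1+\kappa)\Delta=O(1/P_2).\tag{23}$$
All terms on the left are nonnegative. From (11) and (17), we also have $EL\le n(s_2-R)=O(1/\rho)$.

Now use (14), together with $\Psi_1\le L$ and $G\le\kappa L$:
$$nR_2\le n(s_2-R)+\kappa EL+I(X_2;Y_1|U_1Q)=I(X_2;Y_1|U_1Q)+o(1).\tag{24}$$

Consider the event
$$\mathcal G=\{D_1(Q)+D_2(Q)\le\varepsilon,\ \ \delta_1\le\rho^{-1/2}\}.$$
It depends only on $(Q,U_1)$. By Markov's inequality, $\Pr(\mathcal G^c)=O(\rho^{-1/2})$. Apply Lemma 5 conditionally on $\mathcal G$, and apply (P5) on its complement. This gives
$$I(X_2;Y_1|U_1Q)\le(K_m+o(1))\,\lambda P_2\,E[\delta_1\mathbf 1_{\mathcal G}]+o(1).\tag{25}$$

On $\mathcal G$, (15) gives $\kappa L-G\ge(\kappa-o(1))\delta_1$. Elsewhere $\kappa L-G\ge0$. So (23) gives
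$$\lambda P_2\,E[\delta_1\mathbf 1_{\mathcal G}]\le(1+o(1))\,nx.$$
Together with (24) and (25), this proves (22).

### An achievable pair that violates (22)

Choose independent $V_1^\circ,V_2^\circ\in\mathbb R^n$ with $G^\circ\ge(\kappa-1/P_2)L^\circ$. By (16), $c\le L^\circ\le C$. Put
$$t=\frac{s_2-s_1-j/(\lambda P_2)}{1+\kappa},\qquad\tau=\frac{nt}{L^\circ}.$$
By (17), $0<\tau=O(1/\rho)$ for large $\rho$.

Use the scheme of Lemma 4(ii) with probability $\tau$, and use mode $\star$ otherwise. Take block length $nd$. Equality holds in (11), so Lemmas 4(ii) and 6 give
$$\frac A{nd}\ge s_1+\kappa t-o(1/P_2),\qquad\frac B{nd}\ge s_2-\frac j{\lambda P_2}-t-o(1/P_2).$$
By the choice of $t$, both main terms equal
$$\frac{s_1+\kappa s_2}{1+\kappa}-\frac\kappa{1+\kappa}\cdot\frac j{\lambda P_2}.$$

By Lemma 6 and (21), the hypothesis of Lemma 4(i) holds for this scheme and our $r$ when $\rho$ is large. Hence $\mathcal C$ contains a pair with
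$$x\le j+o(1),\qquad R_2\ge\Big(1+\frac1{3k}\Big)j.$$
For large $k$ we have $K_m=1+(k-4)^{-3/2}<1+\frac1{3k}$. Since $j>0$ does not depend on $\rho$, this pair violates (22) for all large $\rho$. It therefore lies outside $\mathcal H_n$. ∎

## 7. Proof of Theorem 2

Let $n=1$ and $a=b$. Put
$$\ell=\tfrac12\log\tfrac1a,\qquad\sigma=\tfrac12\big(\tfrac1a-a\big),\qquad\Omega=L-G=\delta_1+\delta_2+\Psi_1+\Psi_2-\ell.$$
The expression $\Omega$ is symmetric in the two users, and $0<\delta_i\le\ell$.

### 7.1 A scalar inequality

**Lemma 7.** *There is $a_0\in[\frac12,1)$ such that, for $a\in(a_0,1)$, all independent real $V_1,V_2$ satisfy $\Omega\ge\frac12\min(\delta_1,\delta_2)$.*

*Proof.* Put $\xi=1-a\le\frac12$. All constants in this proof are absolute. Concavity of $\iota_2$, Lemma 3 with $s=\frac14$, and (10) give
$$\iota_2(1)-\iota_2(a)\le2\xi\,[\iota_2(1)-\iota_2(\tfrac12)]\le\Psi_2+C\xi\,(\delta_1/\xi)^{6/5}.$$
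So there is $\epsilon_0>0$ such that $G\le\delta_1/2$ whenever $\delta_1\le\epsilon_0\xi$.

We also have $G\le\frac\xi2e_{V_2}(\frac12)$. Hence $e_{V_2}(\frac12)\le\epsilon_0$ implies $G\le\delta_1/2$, whatever the value of $\delta_1$. In that case $\Omega\ge\delta_1/2$. Symmetrically, $e_{V_1}(\frac12)\le\epsilon_0$ implies $\Omega\ge\delta_2/2$.

It remains to treat the case $e_{V_i}(\frac12)>\epsilon_0$ for both $i$. Independently for the two users, let $V_i'$ be a conditionally independent copy of $V_i$ given the observation $V_i/\sqrt2+Z'$. Then $E(V_i-V_i')^2>2\epsilon_0$. Also, $(V_i-V_i')/\sqrt2$ is a difference of two standard normal variables, so its fourth moment is bounded. Hence there is a fixed compact interval $\mathcal K\subset(0,\infty)$ with $\Pr(|V_i-V_i'|\in\mathcal K)\ge c$.

Given the unordered pair $\{V_i,V_i'\}$, the variable $V_i$ is uniform on that pair. For two uniform two-point laws, $\psi$ is a continuous function of the two spacings. It is positive when both spacings are positive, because the factor $e^{-vv'}$ in the Gaussian likelihood prevents the posterior from factorizing.

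By (P3) and compactness, $\Psi_2\ge c_0>0$, uniformly for $\beta^2\in[\frac12,1]$. Choose $a_0$ so that $\ell\le c_0$ for $a>a_0$. Then $G\le0$ and $\Omega\ge\delta_1$. ∎

Fix $a\in(a_0,1)$, and note that $\ell<\frac12$. In this section put
$$\Delta=\frac{s_1+s_2}2-R,\qquad\Xi=\frac a2+\frac\sigma2+\frac\sigma{4\ell}.$$

### 7.2 Upper bound for $\mathcal H_1$

We show that every pair in $\mathcal H_1$ satisfies
$$2\lambda P_1\Delta\ge\Xi/K_m-o(1).\tag{26}$$
We may assume that $2\lambda P_1\Delta\le\Xi$ and that the pair comes from a scheme. By (11) and (17),
$$D_1+D_2+E\Omega\le2\Delta,\qquad EG\ge R-s_1=\frac\sigma{2\rho}+o(1/\rho).\tag{27}$$
Since $\Omega\ge0$, we have $B\le s_2-EG\le R+2\Delta$. Then (13) gives
$$\Theta\ge-2\Delta.\tag{28}$$

Write $\Theta=E\Theta(Q)$, and let a bar denote conditional expectation given $Q=q$. Call $q$ *good* if $D_1(q)+D_2(q)+\overline\Omega\le\varepsilon$. The other values of $q$ have total probability $O(\rho^{-2})$. By (P5), they contribute at most $o(1/\rho)$ to $\Theta$.

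For good $q$, conditional independence and Lemma 7 give
$$\overline{\delta_1}\;\overline{\delta_2}=\overline{\delta_1\delta_2}\le2\ell\varepsilon.$$
Say that a good $q$ has *type 1* if $\overline{\delta_1}\le\overline{\delta_2}$, and *type 2* otherwise. In the next two cases, all information quantities are conditioned on $Q=q$.

**Type 1.** Here $\overline{\delta_1}=o(1)$. By (15) and $-G\le\Omega$,
$$c\,\overline{(\ell-\delta_2)^2}\le C\,\overline{\delta_1}+\overline\Omega=o(1).$$
Also,
$$G\le\min(C\delta_1^{6/5},\,\ell-\delta_2)\le C\delta_1(\ell-\delta_2)^{1/6}.$$
Conditional independence now gives $\overline G\le o(1)\,\overline{\delta_1}$. Hence
$$\overline{\delta_1}\le\overline L\le(1+o(1))\,\overline\Omega.\tag{29}$$

Use the chain rule, the inequality $I(X_2;Y_2|U_2)\le I(X_2;Y_2|U_1U_2)$, and (12). They give
$$\Theta(q)\le I(X_2;Y_1|U_1)-I(X_2;Y_2)+\overline G+\overline{\Psi_1}.$$
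The last two terms sum to at most $2\overline L=O(\varepsilon)$. By (18) and $D_2(q)\le\varepsilon$,
$$I(X_2;Y_2)=h(Y_2)-h(\beta X_1+Z)\ge\frac12\log\frac{S_2}{1+aP_1}-O(\sqrt\varepsilon)=\frac1{2a\rho}+o(1/\rho).$$
Applying (19) and (29), we obtain
$$\Theta(q)\le(K_m+o(1))\,\lambda P_2\,\overline\Omega-\frac1{2a\rho}+o(1/\rho).\tag{30}$$

**Type 2.** Exchanging the users in the proof of (29) gives $\overline{\delta_2}\le(1+o(1))\overline\Omega$. Put $J_2=J(V_2+Z/\sqrt a)$. By (18), (P1) and Jensen's inequality,
$$\Theta(q)\le I(U_2;X_2+Z/\sqrt a)\le\tfrac12\log(P_2\overline{J_2})+o(1).$$
For $y>0$ we have $\frac12\log y\le\frac{ay}2+\ell-\frac12$. By (10) for user 2, $aJ_2/2\le\lambda\delta_2$. Therefore
$$\Theta(q)\le(1+o(1))\,\lambda P_2\,\overline\Omega-\frac1{2a\rho}-\big(\tfrac12-\ell-o(1)\big).\tag{31}$$
The term $-1/(2a\rho)$ has been inserted at the cost of changing the last $o(1)$.

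**Averaging.** Let $\tau$ be the probability of type 2. We always have $\overline G\le\ell$, and for type 1 we have $\overline G\le O(\varepsilon)$. So (27) gives $\tau\ge(1-o(1))\,\sigma/(2\ell\rho)$.

Average (30) and (31), use (27) and (28), and multiply by $\rho$. The result is
$$(K_m+o(1))\,2\lambda P_1\Delta\ge\frac1{2a}+\Big(\frac12-\ell\Big)\frac\sigma{2\ell}-o(1)=\Xi-o(1).$$
This proves (26).

### 7.3 A larger achievable sum rate

Combine the following three full-power modes. All quantities below are per letter. Recall that $\lambda=a^2/(1-a)$.

**Mode 1.** The inputs are Gaussian, $U_1$ is constant, and $U_2=X_2$. Then $D_i=0$, $G=0$, and
$$\Omega=\frac12\log\frac{P_1+1/a}{P_1+1},\qquad\Theta=\frac12\log\frac{S_1}{1+P_1}-\frac12\log\frac{S_2}{1+aP_1}.$$
Hence $\lambda P_1\Omega\to a/2$ and $\rho\Theta\to-\sigma$.

**Mode 2.** The inputs are Gaussian and $U_1=X_1$. Also $X_2=U_2+V_2$, with independent Gaussian summands and $\operatorname{Var}V_2=aP_2$. Then $D_i=0$, $L=\ell$, and
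$$\Omega=\frac12\log\frac{aP_2+1/a}{aP_2+1},\qquad\Theta=\frac12\log\frac{1+aP_2}{1+a^2P_2}-O(1/\rho).$$
Hence $\lambda P_2\Omega\to\frac12$, $G\to\ell$ and $\Theta\to\ell$.

**Mode $\star$.** By Lemma 6 and (21), $D_i=O(1/P_1)$, $G=0$, $\lambda P_2E\Omega\le j+o(1)$, and $\Theta\ge(1+\frac1{2k})j-o(1)$.

Give mode $\star$ probability $\sigma/(2r\rho)$ and mode 2 probability $\tau$. Give mode 1 the remaining probability. Since
$$B-A=s_2-s_1-E[L+G]+D_1-D_2,$$
we can choose $\tau=(1+o(1))\,\sigma/(2\ell\rho)$ so that $A=B$. For the combined scheme,
$$\liminf_{\rho\to\infty}\rho\,\Theta\ge-\sigma+\frac\sigma2+\frac\sigma2\cdot\frac{1+1/(2k)}{1+1/(3k)}>0.$$

We now check the hypothesis of Lemma 4(i), with the per-letter value of $I(U_2;Y_2|Q)$ in the role of $r$.

- $I(U_2;Y_2|Q)\le I(U_2;Y_1|U_1Q)$, because $\Theta\ge0$ for large $\rho$.
- $I(U_2;Y_2|Q)\le I(U_2;Y_2|U_1Q)$, because $U_1$ and $U_2$ are conditionally independent.
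- $I(U_2;Y_1|Q)\le I(U_2;Y_2|Q)$, because $X_1$ is Gaussian and $a/(1+P_1)<1/(1+aP_1)$. The channel from $X_2$ to $Y_1$ is therefore a degraded version of the channel from $X_2$ to $Y_2$.

So the sum rate $A=B$ is achievable. At this rate, $2\Delta=E\Omega+D_1+D_2$, and $D_i=O(1/(\rho P_1))$. Hence
$$2\lambda P_1\Delta\le\frac a2+\frac\sigma{4\ell}+\frac\sigma2\cdot\frac jr+o(1)=\Xi-\frac\sigma{2(3k+1)}+o(1).$$

Comparing this with (26) gives
$$\max_{\mathcal C}R-\max_{\mathcal H_1}R\ge\frac1{2\lambda P_1}\Big(\frac\sigma{2(3k+1)}-\frac\Xi{(k-4)^{3/2}}-o(1)\Big).$$
The constants $\sigma$ and $\Xi$ depend only on $a$. So for every large even $k$, the expression in parentheses has a positive limit as $\rho\to\infty$. ∎

## 8. Scope of the results

The powers in the counterexamples are large and the proved gaps are small, as is consistent with the one-bit theorem [5]. We have not tried to optimize either. In Theorem 1 the powers depend on $n$, so we do not claim that one channel defeats every finite order.

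The argument needs both cross links, since Lemma 5 uses near-Gaussianity of both outputs. It does not decide the Gaussian Z-channel or the fully symmetric channel with $P_1=P_2$.
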